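# Non-equilibrium steady states for rotor chains and strongly pinned oscillator chains of arbitrary length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Hamiltonian chains whose ends are coupled to Langevin baths at arbitrary temperatures and driven by time-periodic forces. We treat rotors, and polynomial oscillators with convex coupling whose pinning grows faster than the coupling, such as the $\varphi^4$ chain. For every length we prove that a steady state exists, is unique, and attracts every initial condition at an explicit stretched exponential or exponential rate. Existence was previously known for at most four rotors and for three oscillators. For $N$ rotors we obtain the rate $\exp(-ct^{1/(2\lceil N/2\rceil-2)})$ conjectured by Cuneo and Eckmann, and we show that the exponent is optimal.

## 1. Introduction

### 1.1 The models

Let $N\ge3$ and
$$H(q,p)=\sum_{i=1}^N\Big(\frac{p_i^2}2+U_i(q_i)\Big)+\sum_{i=1}^{N-1}V_i(q_{i+1}-q_i).$$
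We consider two classes of chains.

* **(R) Rotors.** Here $q_i\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and $U_i=0$. Each $V_i$ is real analytic with $(V_i')^2+(V_i'')^2>0$. The standard example is $V_i=-\cos$.
* **(O) Strongly pinned oscillators.** Here $q_i\in\mathbb R$. Each $U_i$ is a polynomial with leading term $\alpha_iq^{2k}$, $\alpha_i>0$. Each $V_i$ is a polynomial of degree $2\ell$ with $V_i''>0$, and $1\le\ell<k$. The $\varphi^4$ chain is the case $k=2$, $\ell=1$.

In case (R) we use the conventions $1/k=0$ and $\ell=1$.

The set of bath sites is $\mathcal B=\{1,N\}$ or $\mathcal B=\{1\}$. For $b\in\mathcal B$ let $\gamma_b,T_b>0$, let $S_b$ be smooth and $\tau$-periodic, and let $w_b$ be independent Brownian motions. The dynamics is
$$dq_i=p_i\,dt,\qquad dp_i=-\partial_{q_i}H\,dt+\mathbf 1_{i\in\mathcal B}\Big[(S_i(t)-\gamma_ip_i)\,dt+\sqrt{2\gamma_iT_i}\,dw_i\Big].\tag{1.1}$$
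We write $P_{s,t}$ for the transition kernels and $\mathcal L$ for the space-time generator, which includes $\partial_t$. Solutions are global, because $H$ has compact sublevel sets and $\mathcal LH\le C$.

### 1.2 Previous results

When the coupling grows at least as fast as the pinning, existence of a steady state and exponential mixing are known for all $N$. This is due to Eckmann, Pillet and Rey-Bellet [EPR], Eckmann and Hairer [EH], Rey-Bellet and Thomas [RT], Carmona [Ca], and Cuneo, Eckmann, Hairer and Rey-Bellet [CEHR].

In cases (R) and (O), a site of high energy oscillates fast and almost decouples from its neighbours. Out of equilibrium, even existence of a steady state was known only for very short chains.

* Hairer and Mattingly [HM] proved it for three oscillators with harmonic coupling and pinning $|q|^{2k}/2k$, for real $k>3/2$. They left longer chains open, including the $\varphi^4$ chain, and predicted the dissipation rate by a formal calculation.
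* Cuneo, Eckmann and Poquet [CEP] proved it for three rotors, and Cuneo and Eckmann [CE] for four, with rate $e^{-c\sqrt t}$. For $N$ rotors, the exponent $1/(2\lceil N/2\rceil-2)$ is conjectured in [CE, Remark 5.3]. Cuneo and Poquet [CP] proved that $1/2$ is optimal for two rotors with one bath.
* For long chains without noise, dissipation estimates were obtained by Cuneo, Eckmann and Wayne [CEW] and by Dymov, Lokutsievskiy and Sarychev [DLS]. As [DLS] explains, their Lyapunov function does not survive the addition of noise.

Our starting point is Holbach's work [Ho] on positive Harris recurrence of degenerate diffusions with periodic input. The periodically driven chain is one of his two motivating examples, and he notes that his Lyapunov methods fail for it.

### 1.3 Results

Let $d=\max_i\operatorname{dist}(i,\mathcal B)$. Thus $d=\lceil N/2\rceil-1$ for two baths and $d=N-1$ for one. Put
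$$\kappa=2d\Big(1-\frac1k\Big)-\frac{2(\ell-1)}k>0.$$
With two baths, $\kappa=2\lceil N/2\rceil-2$ for rotors and $\kappa=\lceil N/2\rceil-1$ for the $\varphi^4$ chain.

**Theorem 1.** *Assume (R) or (O), and let $0<\theta<1/\max_bT_b$.*

*(a) There is a unique $\tau$-periodic family of probability measures $(\pi_t)$ with $\pi_sP_{s,t}=\pi_t$. It satisfies $\sup_t\int e^{\theta H}d\pi_t<\infty$. The process sampled at multiples of $\tau$ is positive Harris recurrent. If the $S_b$ are constant, then $\pi_t=\pi$ is the unique invariant probability measure.*

*(b) The quantity $R_\theta(t)=\sup_xe^{-\theta H(x)}\|P_{0,t}(x,\cdot)-\pi_t\|_{TV}$ satisfies*
$$R_\theta(t)\le C\exp\big(-c\,t^{\min(1,1/\kappa)}\big).$$

*(c) For rotors, and for oscillators with harmonic coupling, we have $\kappa\ge1$ and the exponent is optimal: for every $\eta>0$, $R_\theta(t)\ge\exp(-t^{1/\kappa+\eta})$ for all large $t$.*

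No smallness is assumed of the temperature difference, the forces or the coupling. The constants depend on $N$, so the theorem says nothing about Fourier's law.

The main step is a Lyapunov function with the dissipation rate $H^{1-\kappa}$ predicted in [HM, Section 2].

**Theorem 2.** *Under the same assumptions there are $\delta,c,C,H_0>0$ and a smooth function $W(t,x)\ge1$, $\tau$-periodic in $t$, such that on $\{H\ge H_0\}$*
$$e^{\theta H}\le W\le e^{\theta H+CH^{1-\delta}},\qquad\mathcal LW\le-cH^{1-\kappa}W.$$

### 1.4 Idea of the proof

At high energy, $H$ is close to a strictly convex function $h(I)$ of the actions. The obstacle for long chains is that resonant sites exchange energy in a complicated way. We never analyse this motion.

Near a point $I^*$ with frequency vector $v=\nabla h(I^*)$, we replace $h$ by its tangent plane $G=h(I^*)+v\cdot(I-I^*)$. Every term that is resonant at $I^*$ Poisson commutes with $G$. So after a normal form transformation, only the baths change $G$. Their effect is quadratic in the fast oscillation $u_b$ of the bath site, and equals $-\gamma_b\langle u_b^2\rangle$ to leading order. We estimate $u_b$ from the linearised equations of motion.

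It remains to glue these local functions. We raise each tangent plane slightly and add the exponentials. By strict convexity, each term is cut off only where another term is overwhelmingly larger.

The combination of resonant normal forms with convexity comes from Nekhoroshev theory [Ne, Lo]; see [DH] for related perturbation theory in chains. Averaging correctors were used for short chains in [HM, CEP, CE], and sums of exponentials in [CEP, CE]. The transmission of dissipation to a single fast rotor was identified in [CEW].

## 2. Cells and normal forms

### 2.1 Scaling

For a large energy scale $E$ put
$$A=E^{1/(2k)},\qquad\varepsilon=AE^{-1/2},\qquad\nu=\varepsilon^2A^{2\ell-2}.$$
Let $\mu=1/A$ in case (O) and $\mu=\varepsilon$ in case (R). Let $\beta=1$ if $\ell=1$ and $\beta=A$ if $\ell\ge2$. Since $\ell\ge2$ forces $k\ge3$,
$$E^{-1/2}\le\varepsilon\le\varepsilon\beta\le\mu,\quad\varepsilon\beta^2\le1,\quad\nu\le\mu^2,\quad A\nu\le\mu,\quad\nu^2\varepsilon^{4d-4}=E^{-\kappa}.\tag{2.1}$$

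Write the original variables as $(Aq,E^{1/2}p)$. Unless stated otherwise, $q,p$ now denote these scaled variables. Time is not rescaled. Put
$$\mathcal H=H/E=|p|^2/2+\mathcal U(q),\qquad X=\{\cdot,\mathcal H\},\qquad D_b=\partial_{p_b}=\{q_b,\cdot\}.$$
Then
$$\mathcal L=\partial_t+\varepsilon^{-1}X+\sum_{b\in\mathcal B}\Big[\gamma_bT_bE^{-1}D_b^2+(E^{-1/2}S_b-\gamma_bp_b)D_b\Big].\tag{2.2}$$
Define $\mathcal Nf=\mathcal Lf+\theta\sum_b\gamma_bT_b(D_bf)^2$, so that
$$\mathcal Le^{\theta Ef}=\theta E\,(\mathcal Nf)\,e^{\theta Ef}.\tag{2.3}$$

Let $h=\sum h_i$, where $h_i=p_i^2/2+\alpha_iq_i^{2k}$ in case (O) and $h_i=p_i^2/2$ in case (R). On bounded sets, $\mathcal H-h$ and its derivatives are bounded by constants times $\mu$.

Let $(I_i,\phi_i)$ be action-angle variables for $h_i$. In case (R) they are $(p_i,q_i)$. In case (O), homogeneity gives, for $I_i>0$,
$$q_i=I_i^{1/(k+1)}Q_i(\phi_i),\qquad p_i=I_i^{k/(k+1)}P_i(\phi_i),\qquad h_i=\mathrm{const}\cdot I_i^{2k/(k+1)},$$
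with $Q_i,P_i$ smooth and nonconstant. In both cases, on bounded sets, $h_i''\ge c$ and the frequencies $\omega_i=h_i'(I_i)$ satisfy $h_i\le C\omega_i^2$.

### 2.2 Cells

Put $M=30N$ in case (R) and $M=30N+4k$ in case (O). Fix $\delta>0$. A **cell** is a triple $(E,\rho,v)$ such that, with $r=\rho^M$:

* **(C1)** $0<\rho\le E^{-\delta}$ and $\mu\le r^{10}$;
* **(C2)** $v=\nabla h(I^*)$ for some $I^*$ with $\frac12\le h(I^*)\le3$;
* **(C3)** if $m\in\mathbb Z^N$ and $|m|\le E^\delta$, then $m\cdot v=0$ or $|m\cdot v|\ge\rho$.

We also put $\lambda=r^{1/4}$. Thus $\mu\ll r\ll\lambda\ll\rho\ll1$. Constants may depend on the model, $\theta$ and $\delta$, but never on the cell. We always take $E$ larger than such a constant.

Call site $i$ *fast* if $v_i\ne0$, in which case $|v_i|\ge\rho$. Otherwise call it *slow*. The *normalised coordinates* are
$$\big(\phi_i,\ (I_i-I_i^*)/r\big)\ \text{ at fast sites},\qquad\big(q_i/r^{1/k},\ p_i/r\big)\ \text{ at slow sites}.$$
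Let $\mathcal D_s$ be the set where all non-angular normalised coordinates have modulus at most $s$.

**Notation.** We write $f=O(a)$ if $f$ and each of its derivatives, in $t$ and in the normalised coordinates, are bounded by a constant times $a$. The constant may depend on the order of the derivative. A differential operator is $O(a)$ if its coefficients in these coordinates are $O(a)$. For example,
$$f=O(a)\quad\Longrightarrow\quad\{f,\cdot\}=O(ar^{-3/2}).\tag{2.4}$$

At a fast oscillator site, $I_i^*\ge c\rho^3\gg r$. Hence $q_i,p_i=O(1)$ and $h_i''=O(\rho^{-2})$ on $\mathcal D_3$.

Define
$$G=h(I^*)+v\cdot(I-I^*),\qquad\Delta=h-G,\qquad\Theta=\{\cdot,G\}=v\cdot\partial_\phi.$$
The function $G$ involves only fast sites, so it is smooth. On $\mathcal D_3$, for some constant $c_0>0$,
$$\Delta\ge0,\qquad\Delta\ge4c_0r^2\ \text{ outside the interior of }\mathcal D_1,\qquad\{\cdot,\Delta\}=O(r^{1/2}).\tag{2.5}$$
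The first two claims follow from $h_i''\ge c$ at fast sites and the formula for $h_i$ at slow sites. For the third, a fast site contributes $(\omega_i-v_i)\partial_{\phi_i}=O(r\rho^{-2})$, and a slow site contributes $O(r^{1-1/k})$.

Let $\langle f\rangle$ be the average of $f$ along the flow of $\Theta$. It retains the Fourier modes $f_me^{\mathrm im\cdot\phi}$ in the fast angles for which $m\cdot v=0$. A function or operator is *invariant* if this flow preserves it. Invariant operators commute with $\Theta$ and with $\langle\cdot\rangle$. Put
$$\Theta^{-1}f=\sum_{|m|\le E^\delta,\ m\cdot v\ne0}\frac{f_m}{\mathrm i\,m\cdot v}e^{\mathrm im\cdot\phi}.$$
If $f=O(a)$, its Fourier coefficients decay faster than any power, uniformly in the cell. So by (C3), for every $n$,
$$\Theta^{-1}f=O(a/\rho),\qquad\Theta\Theta^{-1}f=\Theta^{-1}\Theta f=f-\langle f\rangle+O(aE^{-n}).\tag{2.6}$$

### 2.3 Normal form

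**Lemma 3.** *There is a symplectic embedding $\Psi:\mathcal D_2\to\mathcal D_3$ with $\Psi=\mathrm{id}+O(r^8)$ and $\Psi(\mathcal D_1)\supset\mathcal D_{1/2}$, such that*
$$\mathcal H\circ\Psi=h+Z+O(E^{-10N}),\qquad Z=O(\mu)\ \text{ invariant}.$$

*Proof.* Suppose $\mathcal H=h+Z+f$, where $Z=O(\mu)$ is invariant and $f=O(a)$ with $a\le\mu$. Initially this holds with $Z=0$ and $a=\mu$.

Let $\chi=\Theta^{-1}f$. Its Hamiltonian vector field is $O(ar^{-2})$, hence $O(r^8)$. By (2.4)–(2.6),
$$\{\mathcal H,\chi\}=-\Theta\chi-\{\chi,\Delta\}+\{Z+f,\chi\}=-f+\langle f\rangle+O(ar^{1/2}/\rho).$$
Consequently $\{\{\mathcal H,\chi\},\chi\}=O(ar^8)$. By Taylor's formula, the time-one map of $\chi$ transforms $\mathcal H$ into $h+(Z+\langle f\rangle)+O(ar^{1/2}/\rho)$.

Since $r^{1/2}/\rho\le E^{-\delta}$, a bounded number of steps suffices. Each map and its inverse move points by $O(r^8)$, which gives the claims about domains. ∎

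From now on we work on $\mathcal D_2$ in the new coordinates. The objects $q_i,p_i,\mathcal H,X,D_b,\mathcal L$ are pulled back by $\Psi$. The objects $I,\phi,G,\Delta,\Theta,\langle\cdot\rangle$ keep their coordinate formulas. Thus
$$\mathcal H=G+\Delta+O(\mu),\qquad X=\Theta+Y+O(E^{-9N}),\tag{2.7}$$
where $Y=\{\cdot,\Delta+Z\}=O(r^{1/2})$ is invariant and $YG=0$.

The remainders in (2.6) and in the formula for $X$ contribute only $O(E^{-5N})$ to the identities in Sections 3–5. This is smaller than every error term we keep, and we omit these contributions.

Sections 3–5 prove the following local statement.

**Proposition 4.** *For every cell there is a smooth function $\widehat G$ on $\mathbb R\times\mathcal D_2$, $\tau$-periodic in time, with*
$$|\widehat G-G|\le r^3,\qquad|D_b\widehat G|\le C,\qquad\mathcal N\widehat G\le-cE^{-\kappa}.$$

The central quantities are the functions $u_i=\Theta q_i=O(1)$. Note that $D_bG=\{q_b,G\}=u_b$.

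## 3. The response of a slow bath site

In Sections 3 and 4 we assume that all bath sites are slow. We describe the bath at site 1; the other end is symmetric. Let $j\ge1$ be such that sites $1,\dots,j$ are slow and site $j+1$ is fast.

For $i\le j$, the function $q_i$ differs from an invariant coordinate function by $O(r^8)$. So we can write $q_i=\bar q_i+\tilde q_i$, with $\bar q_i$ invariant and $\tilde q_i$ real-valued of average zero. Then $\langle u_i\rangle=0$ and $\tilde q_i=\Theta^{-1}u_i$.

Apply $\Theta$ to Newton's equation $X^2q_i=-(\partial_i\mathcal U)(q)$. Put $K_i=V_i''(A(q_{i+1}-q_i))$ and $K_0=0$. For $i\le j$ we obtain
$$\Theta^2u_i=\varepsilon^2K_iu_{i+1}+\varepsilon^2K_{i-1}u_{i-1}-\big(2\Theta Y+Y^2+\partial_i^2\mathcal U\big)u_i.\tag{3.1}$$
Here $\varepsilon^2K_i=O(\nu)$. Also $\partial_i^2\mathcal U=O(r)$, because $q_i^{2k-2}=O(r)$ at a slow oscillator site.

If $u_i=O(a)$, then (3.1) and (2.6) give $u_i=O(\rho^{-2}(\nu+r^{1/2}a))$. Starting from $a=1$ and iterating a bounded number of times, we get
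$$u_i=O(\nu\rho^{-2}),\qquad A\tilde q_i=O(r)\qquad(i\le j).\tag{3.2}$$

### 3.1 Weighted classes

When $\ell\ge2$, the size of $K_i$ varies greatly over the cell. We keep track of this with a weight $\mathfrak m$ and classes $\mathcal P_i(a)$.

**If $\ell=1$, which includes rotors, simply put $\mathcal P_i(a)=O(a)$ and $\mathfrak m=1$.**

If $\ell\ge2$, define for $i<j$ and $n\ge0$ the invariant functions
$$z_{i,n}=A\lambda^{-n}Y^n(\bar q_{i+1}-\bar q_i)=O(Ar^{n/4}).$$
Fix $n_0$, depending only on $\delta$, such that $z_{i,n_0}=O(r)$. Put $z_i=(z_{i,n})_{n<n_0}$ and
$$\mathfrak m=\prod_{i<j}(1+|z_i|)^{2\ell-2}.$$
Let $\mathcal P_i(a)$ be the class of polynomials in $z_i,\dots,z_{j-1}$, of degree at most $2\ell-2$ in each of these vectors, whose coefficients are functions of class $O(a)$. In particular $\mathcal P_j(a)=O(a)$.

In all cases put $\bar K_i=V_i''(A(\bar q_{i+1}-\bar q_i))$ for $i<j$, and $\Pi=\prod_{i<j}\bar K_i$. These functions are invariant. The following rules hold.

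* **(P1)** If $f\in\mathcal P_1(a)$, then $|f|\le Ca\mathfrak m$. Also $|\Pi|\le C\mathfrak m$.
* **(P2)** The operator $Y$ maps $\mathcal P_i(a)$ into $\mathcal P_i(\lambda a)$. Any $O(1)$ vector field maps it into $\mathcal P_i(\beta a)$.
* **(P3)** The operators $\Theta$, $\partial_t$ and $\langle\cdot\rangle$ preserve $\mathcal P_i(a)$, and $\Theta^{-1}$ maps it into $\mathcal P_i(a/\rho)$.
* **(P4)** For $i<j$,
$$\bar K_i\mathcal P_{i+1}(a)\subset\mathcal P_i(a),\qquad(K_i-\bar K_i)\mathcal P_{i+1}(a)\subset\mathcal P_i(ra),\qquad\mathcal P_i(\varepsilon^2a)\subset\mathcal P_{i+1}(\nu a).$$

Rule (P1) is immediate. Rule (P2) follows from $Yz_{i,n}=\lambda z_{i,n+1}$ and $z_{i,n}=O(A)$. Rule (P4) follows from (3.2), Taylor's formula and $z_i=O(A)$.

In (P3), only $\Theta^{-1}$ needs an argument. For a monomial $z^\alpha$ and $f=O(a)$, put $e=\Theta^{-1}(z^\alpha f)-z^\alpha\Theta^{-1}f$. Since $z^\alpha$ is invariant, $\langle e\rangle=0$, and (2.6) gives $\Theta e=O(aE^{-n})$ for every $n$. By (2.6) again, $e=O(aE^{-n})$ for every $n$.

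### 3.2 Upper and lower bounds

**Lemma 5.** *Put $s=\nu\varepsilon^{2j-2}$ and $a=s\rho^{-2j}$. Then $u_1\in\mathcal P_1(a)$ and*
$$\langle u_1^2\rangle\ge s^2\big(c\,v_{j+1}^6\Pi^2-C\rho^7\mathfrak m^2\big).$$
*Moreover $s\mathfrak m\le C\nu$ and $a\mathfrak m\le C\nu\rho^{-2}$.*

*Proof.* The last assertion follows from $\mathfrak m\le CA^{(2\ell-2)(j-1)}$, which gives $s\mathfrak m\le C\nu^j$.

*Upper bound.* Put $a_i=\nu\rho^{-2}(\varepsilon/\rho)^{2(j-i)}$, so that $a_1=a$. Suppose that $u_i\in\mathcal P_i(\Lambda a_i)$ for all $i\le j$, with $\Lambda\ge1$. This holds for $\Lambda=E^N$. By (3.1) and (P2)–(P4),
$$\Theta^2u_i-\varepsilon^2K_iu_{i+1}\in\mathcal P_i(\lambda\Lambda a_i).\tag{3.3}$$
We also have $\varepsilon^2K_ju_{j+1}=O(\nu)$. Apply $\Theta^{-2}$ to (3.3) for $i=j,j-1,\dots,1$ in turn. This gives $u_i\in\mathcal P_i(\Lambda'a_i)$ with $\Lambda'=1+\lambda\rho^{-2}\Lambda$. Since $\lambda\rho^{-2}\le E^{-\delta}$, after a bounded number of repetitions we may take $\Lambda=1$.

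*Lower bound.* In (3.3) with $\Lambda=1$ and $i<j$, rule (P4) lets us replace $K_i$ by the invariant function $\bar K_i$. Combining these relations gives
$$\Theta^{2j}u_1-\varepsilon^{2j}\,\Pi\,K_ju_{j+1}\in\mathcal P_1(\lambda a).\tag{3.4}$$
Furthermore $\varepsilon^2K_ju_{j+1}=\nu\big(v_{j+1}F+O(\rho^4)\big)$, where
$$F=V_j''(\phi_{j+1}-\bar q_j)\ \text{ in case (R)},\qquad F=c\,I_{j+1}^{\frac{2\ell-1}{k+1}}\big(Q_{j+1}^{2\ell-1}\big)'(\phi_{j+1})\ \text{ in case (O)}.$$
In case (O) we used $q_j=O(r^{1/k})=O(\rho^4)$. The power of $I_{j+1}$ is comparable to $v_{j+1}^{(2\ell-1)/(k-1)}$, which is at least $cv_{j+1}^2$.

In both cases $F$ is a nonconstant function of $\phi_{j+1}$, and its other arguments are invariant. Since $v_{j+1}\ne0$, there is a fixed integer $m\ne0$ with $|\langle e^{-\mathrm im\phi_{j+1}}F\rangle|\ge cv_{j+1}^2$. Cauchy–Schwarz, integration by parts along $\Theta$, and (3.4) now give
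$$\langle u_1^2\rangle^{1/2}\ge|\langle e^{-\mathrm im\phi_{j+1}}u_1\rangle|\ge c\,|\langle e^{-\mathrm im\phi_{j+1}}\Theta^{2j}u_1\rangle|\ge s\big(c|v_{j+1}|^3|\Pi|-C\rho^4\mathfrak m\big).$$
The inequality $(x-y)_+^2\ge x^2/2-y^2$ finishes the proof. ∎

## 4. The transmission factor is large on time average

The factor $|\Pi|$ can be much smaller than $\mathfrak m$, and for rotors it can vanish. We show that this does not persist in time. First we record the standard bracket condition.

**Lemma 6.** *For a chain of type (R) or (O) of any length, $\partial_{p_1}$ and the iterated brackets of $\partial_{p_1}$ and $X$ span every tangent space. The same holds if friction is added to $X$.*

*Proof.* The $C^\infty$-module generated by these fields is closed under brackets and under $[X,\cdot]$. Suppose it contains $\partial_{p_1},\dots,\partial_{p_i}$. Bracketing with $X$ shows that it contains $\partial_{q_i}$. Bracketing $X$ repeatedly with $\partial_{q_i}$ shows that it contains $V_i^{(n)}\partial_{p_{i+1}}$ for all $n\ge2$. These coefficients have no common zero, since $V_i''$ is analytic and not identically zero. Induction on $i$ proves the claim. ∎

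**Lemma 7.** *Consider (R) in the original variables. Let $j\ge2$ and $j+1\notin\mathcal B$. Write $y_i=q_{i+1}-q_i$ and $J=\prod_{i<j}V_i''(y_i)^2$. There are $c,C>0$ such that, for every starting time $t_0$ and every initial state $x$ with $|p_{j+1}-p_j|\ge C$,*
$$\mathbb E_{t_0,x}\int_0^1J(q(t_0+t))\,dt\ge c.$$

*Proof.* Otherwise there are data $(t_n,x_n)$ with $|p^n_{j+1}-p^n_j|\to\infty$ for which the expectation tends to zero. Shift time to $[0,1]$ and drive all solutions by the same Brownian motions. Pass to a subsequence along which $t_n$ modulo $\tau$ and the initial angles converge, and $p_1^n$ and all $p_{i+1}^n-p_i^n$ converge in $[-\infty,\infty]$.

Call a bond $i\le j$ *broken* if $|p_{i+1}^n-p_i^n|\to\infty$, or if $i=1$ and $|p_1^n|\to\infty$. Bond $j$ is broken. Fix the Brownian paths.

*Broken bonds.* The forces are bounded. Hence $p_1^n(t)-e^{-\gamma_1t}p_1^n$ and $p_i^n(t)-p_i^n$, for $2\le i\le j+1$, are bounded uniformly in $n$ and $t\le1$. So on a broken bond, $y_i^n(t)$ is a uniformly Lipschitz function plus a phase $\Phi_n(t)$. Either $\Phi_n$ is linear with diverging slope, or $\min|\Phi_n''|\to\infty$.

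Van der Corput's lemma, and an integration by parts for the Lipschitz factor, give
$$\sup_{t\le1}\Big|\int_0^te^{\mathrm imy_i^n(t')}\,dt'\Big|\to0\qquad(m\in\mathbb Z\setminus\{0\}).$$
Thus the occupation measure of $y_i^n$ tends to the uniform measure on $\mathbb T$, and $\int_0^tV_i'(y_i^n)\,dt'\to0$ uniformly in $t\le1$.

*Unbroken bonds.* The broken bonds cut $\{1,\dots,j\}$ into blocks. By Gronwall's lemma, the bond variables inside each block converge uniformly to those of that block with the broken bonds removed. For a block not containing site 1, we first subtract a common initial velocity. We claim that almost surely the limit satisfies $V_i''(y_i(t))\ne0$ for almost every $t$.

For the block containing site 1, the limit has a density at each $t>0$. This follows from Lemma 6 and Hörmander's theorem, after removing $S_1$ by Girsanov's theorem. Since $V_i''$ has finitely many zeros, Fubini's theorem proves the claim.

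Any other block is an isolated Hamiltonian chain, so its motion is analytic for all time. If the claim failed, $y_i$ would be identically equal to a zero of $V_i''$, where $V_i'\ne0$. The total momentum of the sites of the block to the left of bond $i$ would then grow linearly for all time. This contradicts conservation of energy.

*Conclusion.* For every bond $i<j$, broken or not, we have almost surely
$$\lim_{\eta\to0}\limsup_n\operatorname{Leb}\{t\le1:|V_i''(y_i^n(t))|\le\eta\}=0.$$
Hence $\liminf_n\int_0^1J\,dt>0$ almost surely. Fatou's lemma gives a contradiction. ∎

**Lemma 8.** *In the setting of Section 3 there is a smooth, $\tau$-periodic function $\psi$ on $\mathbb R\times\mathcal D_2$ with*
$$\mathcal L\psi\le\Pi^2-c\,\mathfrak m^2,\qquad|\psi|\le C\mathfrak m^2,\qquad|D_b\psi|\le C\mu^{-1}\mathfrak m^2\quad(b\in\mathcal B).$$

*Proof.* If $j=1$, or in case (O) with $\ell=1$, then $\Pi$ is a nonzero constant and $\mathfrak m=1$. Take $\psi=0$.

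*Case (R), $j\ge2$.* In the original variables put
$$\psi(t_0,x)=-\int_0^1(1-t)\,\mathbb E_{t_0,x}J(q(t_0+t))\,dt.$$
The noise is additive and all derivatives of the drift are bounded. So $\psi$ is smooth and bounded, with bounded derivatives. In scaled variables this gives $|D_b\psi|\le CE^{1/2}=C/\mu$. Kolmogorov's equation and integration by parts give
$$\mathcal L\psi=J-\int_0^1\mathbb E_{t_0,x}J(q(t_0+t))\,dt.$$
On the cell, $J=\Pi^2+O(r)$, and the original momenta satisfy $|p_{j+1}-p_j|\ge E^{1/2}\rho/2$. Lemma 7 gives the result.

*Case (O), $\ell\ge2$.* For $\xi\in[0,1]$ put
$$z_i(\xi)=\sum_{n<n_0}z_{i,n}\frac{\xi^n}{n!},\qquad J(\xi)=\prod_{i<j}V_i''(z_i(\xi))^2,\qquad\psi=-\frac\varepsilon\lambda\int_0^1(1-\xi)J(\xi)\,d\xi.$$
Then $J(0)=\Pi^2$, $\Theta\psi=0$, and $\lambda^{-1}Yz_i(\xi)=z_i'(\xi)+O(r)$. Each $D_b$ costs a factor $\beta r^{-3/2}$. So by (2.1),
$$|\psi|+|D_b\psi|+E^{-1}|D_b^2\psi|\le Cr\mathfrak m^2.$$
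Integrating by parts in $\xi$,
$$\mathcal L\psi\le\Pi^2-\int_0^1J(\xi)\,d\xi+Cr\mathfrak m^2.$$
The polynomials $z_i(\xi)$ have bounded degree. By the Remez inequality, $|z_i(\xi)|\ge c|z_i|$ outside a set of $\xi$ of measure $1/(2N)$. Since $V_i''(y)\ge c(1+|y|)^{2\ell-2}$, we get $\int_0^1J\ge c\,\mathfrak m^2$. ∎

## 5. Proof of Proposition 4

Put $\gamma_b'=\gamma_b(1-\theta T_b)>0$. By (2.2) and (2.7), $\mathcal NG=\sum_bg_b$, where
$$g_b=\gamma_bT_bE^{-1}D_bu_b+(E^{-1/2}S_b-\gamma_bp_b)u_b+\theta\gamma_bT_bu_b^2.\tag{5.1}$$

### Case I: some bath site is fast

We have $p_b=Xq_b=u_b+O(r^{1/2})$. Hence $\mathcal NG=-\sum\gamma_b'u_b^2+O(r^{1/2})$. Also $\varepsilon\mathcal L=\Theta+O(r^{1/2})$.

Put $\widehat G=G+\chi$ with $\chi=-\varepsilon\Theta^{-1}\mathcal NG=O(\varepsilon/\rho)$. Then $D_b\chi=O(r)$, and
$$\mathcal N\widehat G=-\sum_b\gamma_b'\langle u_b^2\rangle+O(r^{1/2}/\rho).$$
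At a fast bath site, up to $O(r^8)$, the function $u_b$ equals $v_b$ in case (R) and $v_bI_b^{1/(k+1)}Q_b'(\phi_b)$ in case (O). So $\langle u_b^2\rangle\ge c\rho^4$. Therefore $\mathcal N\widehat G\le-c\rho^4\le-cE^{-\kappa}$.

### Case II: all bath sites are slow

Sections 3 and 4 attach to each bath the objects $j_b,s_b,a_b,\mathfrak m_b,\Pi_b,\psi_b$, with $s_b$ and $a_b$ as in the statement of Lemma 5. Write $\mathcal P^b$ for its class $\mathcal P_1$, and $v_{(b)}$ for the frequency of its nearest fast site. Put
$$\Sigma=\sum_ba_b^2\mathfrak m_b^2.$$
The function $\mathcal NG$ contains terms linear in the small quantities $u_b$. We remove them, leaving errors that are small even compared with $\Sigma$.

**Step 1: splitting the generator.** Write $D_b=\bar D_b+\tilde D_b$, with $\bar D_b=\{\bar q_b,\cdot\}$ and $\tilde D_b=\{\tilde q_b,\cdot\}$. Write $p_b=\bar p_b+\tilde p_b$ with $\bar p_b=\langle p_b\rangle$. Since $b$ is slow, $p_b$, $\bar p_b$ and $u_b$ are $O(r)$.

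From $p_b=Xq_b$ we get $\tilde p_b=u_b+Y\tilde q_b$. Lemma 5 then gives
$$u_b\in\mathcal P^b(a_b),\qquad\tilde q_b\in\mathcal P^b(a_b/\rho),\qquad\tilde p_b-u_b\in\mathcal P^b(\lambda a_b/\rho).\tag{5.2}$$
We have $\mathcal L=\varepsilon^{-1}(\Theta+\mathcal Y)+\tilde{\mathcal L}$, where
$$\mathcal Y=Y+\varepsilon\partial_t+\varepsilon\sum_b\big[\gamma_bT_bE^{-1}\bar D_b^2+(E^{-1/2}S_b-\gamma_b\bar p_b)\bar D_b\big],$$
$$\tilde{\mathcal L}=\sum_b\big[\gamma_bT_bE^{-1}(D_b\tilde D_b+\tilde D_b\bar D_b)+(E^{-1/2}S_b-\gamma_b\bar p_b)\tilde D_b-\gamma_b\tilde p_bD_b\big].$$
The operator $\mathcal Y$ is invariant. By (P2), each $D_b$ or $\bar D_b$ costs a factor $\beta r^{-3/2}$. Hence, by (2.1), $\mathcal Y$ maps $\mathcal P^b(x)$ into $\mathcal P^b(\lambda x)$. Similarly,
$$|\{f,f'\}|\le C\beta^2r^{-3/2}xx'\,\mathfrak m_b\mathfrak m_{b'}\qquad\text{for }f\in\mathcal P^b(x),\ f'\in\mathcal P^{b'}(x').\tag{5.3}$$

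**Step 2: the average drift.** The functions $u_b$, $\bar p_bu_b$ and $\bar D_bu_b$ have average zero. So (5.1) gives
$$\langle g_b\rangle=-\gamma_b'\langle u_b^2\rangle-\gamma_b\langle(\tilde p_b-u_b)u_b\rangle+\gamma_bT_bE^{-1}\langle\tilde D_bu_b\rangle.$$
By (5.2), (5.3) and $E^{-1}\beta^2\le\mu^2$,
$$\big|\langle g_b\rangle+\gamma_b'\langle u_b^2\rangle\big|\le C\lambda\rho^{-1}\Sigma.\tag{5.4}$$

**Step 3: removing the oscillating drift.** By (5.1) and (5.2), $g_b\in\mathcal P^b(ra_b)$. Define
$$g_{b,0}=g_b-\langle g_b\rangle,\qquad g_{b,n+1}=-\mathcal Y\Theta^{-1}g_{b,n}.$$
These functions have average zero, and $g_{b,n}\in\mathcal P^b((\lambda/\rho)^nra_b)$. Fix $n_1$, independent of the cell, such that $g_{b,n_1}=O(E^{-5N})$. Put
$$\chi=\sum_b\chi_b,\qquad\chi_b=-\varepsilon\sum_{n<n_1}\Theta^{-1}g_{b,n}\in\mathcal P^b(\varepsilon ra_b/\rho).$$
The sum telescopes: up to $O(E^{-5N})$,
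$$\varepsilon^{-1}(\Theta+\mathcal Y)\chi=-\sum_b(g_b-\langle g_b\rangle).$$
Using $\varepsilon\beta\le\mu$ for the first bound, and (5.3) with $\varepsilon\beta^2\le1$ for the second,
$$|D_b\chi|\le Cr\,\Sigma^{1/2},\qquad|\tilde D_b\chi|\le Cr^{-1/2}\rho^{-2}\Sigma.$$
In $\tilde{\mathcal L}\chi$, the coefficient of $\tilde D_b\chi$ is $O(r)$. The second-order terms obey the bound for $\tilde D_b\chi$ with an extra factor $E^{-1}\beta r^{-3/2}\le r$. Finally $|\tilde p_b|\le C\Sigma^{1/2}$. Therefore $|\tilde{\mathcal L}\chi|\le Cr^{1/2}\rho^{-2}\Sigma$.

Put $\widetilde G=G+\chi$. Together with (5.4), these estimates give
$$\Big|\mathcal N\widetilde G+\sum_b\gamma_b'\langle u_b^2\rangle\Big|\le C\lambda\rho^{-1}\Sigma,\qquad|D_b\widetilde G|^2\le C\Sigma,\qquad|\widetilde G-G|\le\varepsilon.\tag{5.5}$$

**Step 4: strict negativity.** The choice of $M$ gives $\lambda\rho^{-1}a_b^2\le\rho^7s_b^2$. Put $\Gamma_b=c_1s_b^2v_{(b)}^6$, with $c_1>0$ small. Since $|v_{(b)}|\ge\rho$, Lemma 5 and (5.5) give
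$$\mathcal N\widetilde G\le\sum_b\Gamma_b\big(-\Pi_b^2+C\rho\,\mathfrak m_b^2\big).$$
Set $\widehat G=\widetilde G+\sum_b\Gamma_b\psi_b$. By Lemma 5, $\Gamma_b\mathfrak m_b^2\le C\nu^2$ and $|D_b\widetilde G|\le C\nu\rho^{-2}$. With Lemma 8, this gives the first two bounds of Proposition 4. It also shows that the added term changes the quadratic part of $\mathcal N$ by at most
$$C\mu^{-1}\big(\nu\rho^{-2}+\mu^{-1}\nu^2\big)\sum_b\Gamma_b\mathfrak m_b^2\le Cr\sum_b\Gamma_b\mathfrak m_b^2.$$
Lemma 8 therefore yields
$$\mathcal N\widehat G\le-c\sum_b\Gamma_b\mathfrak m_b^2\le-c\sum_b\Gamma_b.$$

If $j_b<d$ for some $b$, then (2.1) gives $\Gamma_b\ge cE^{-\kappa}\varepsilon^{-4}\rho^6\ge cE^{-\kappa}$.

Otherwise every fast site is at distance exactly $d$ from $\mathcal B$. By (C2), one of them has $|v_i|\ge c$. A bath $b$ at distance $d$ from that site has $j_b=d$ and $v_{(b)}=v_i$. So again $\Gamma_b\ge cE^{-\kappa}$. This proves Proposition 4. ∎

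## 6. Gluing: proof of Theorem 2

**Lemma 9.** *If $\delta$ is small enough, then for each large $E$ there is a family of at most $E^N$ cells $(E,\rho,v)$ with the following property. For every point with $1\le h\le2$, its frequency vector $\omega$ satisfies $|\omega-v|\le r^2$ for some cell of the family.*

*Proof.* Put $\rho_n=E^{-\delta(3M)^n}$ for $0\le n\le N+1$. Choose $\delta$ so small that all these numbers satisfy (C1). Given $\omega$, let
$$L_n=\operatorname{span}\{m\in\mathbb Z^N:\ |m|\le E^\delta,\ |m\cdot\omega|\le2\rho_n\}.$$
These $N+2$ subspaces of $\mathbb R^N$ are nested, so $L_n=L_{n+1}$ for some $n\le N$. Take $\rho=\rho_n$, so that $\rho_{n+1}=r^3$. Let $v$ be the orthogonal projection of $\omega$ onto $L_n^\perp$.

Choose a basis of $L_{n+1}$ among its defining vectors. Its Gram matrix has determinant at least 1 and eigenvalues at most $NE^{2\delta}$. Its least eigenvalue is therefore at least $cE^{-2N\delta}$. Hence
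$$|\omega-v|\le CE^{N\delta}r^3\le r^2/2.$$
Let $|m|\le E^\delta$. If $m\in L_n$, then $m\cdot v=0$. Otherwise $|m\cdot v|\ge2\rho-E^\delta r^2\ge\rho$. This is (C3). In particular each $v_i$ is zero or has the sign of $\omega_i$. So $v$ is a frequency vector, and (C2) follows by continuity.

Finally, for each $n$ keep a maximal $r^2/2$-separated subset of the vectors $v$ obtained in this way. It has at most $Cr^{-2N}\le CE^{N/10}$ elements. ∎

Take these families for all large $E\in2^{\mathbb N}$. For each cell $\mathfrak c$ put
$$W_{\mathfrak c}=\exp\big(\theta E(\widehat G+2c_0r^2)\big).$$
On $\mathcal D_2$ we have $E/4\le H\le4E$. By (2.3), (2.7) and Proposition 4,
$$\mathcal LW_{\mathfrak c}\le-cH^{1-\kappa}W_{\mathfrak c},\qquad\big|\log W_{\mathfrak c}-\theta H-\theta E(2c_0r^2-\Delta)\big|\le2\theta Er^3.\tag{6.1}$$
Note that $E^{9/10}\le Er^2\le E^{1-\delta}$.

Let $\zeta_{\mathfrak c}=O(1)$ be a cutoff with values in $[0,1]$, equal to 1 on $\mathcal D_1$ and supported in the interior of $\mathcal D_2$. Transport $\zeta_{\mathfrak c}W_{\mathfrak c}$ to the original phase space, extend it by zero, and set
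$$W=1+\sum_{\mathfrak c}\zeta_{\mathfrak c}W_{\mathfrak c}.$$
Near a point of large energy $H$, at most $CH^N$ terms are nonzero.

*Upper bound.* Since $\Delta\ge0$, (6.1) gives $W\le e^{\theta H+CH^{1-\delta}}$.

*Lower bound.* Given a point of large energy, choose $E$ so that its scaled version has $1\le h\le2$. Take the cell given by Lemma 9. Then $|I_i-I_i^*|\le Cr^2$ at fast sites, and $h_i\le Cr^4$ at slow sites. So, before the transformation $\Psi$, the point lies in $\mathcal D_{1/2}$ and has $\Delta\le Cr^4$. In the new coordinates it lies in $\mathcal D_1$ and still has $\Delta\le Cr^4$. By (6.1), $W\ge W_{\mathfrak c}\ge e^{\theta H}$.

*Drift.* The difference $\mathcal L(\zeta_{\mathfrak c}W_{\mathfrak c})-\zeta_{\mathfrak c}\mathcal LW_{\mathfrak c}$ is bounded by $CEW_{\mathfrak c}$ and vanishes on $\mathcal D_1$. Outside $\mathcal D_1$ we have $\Delta\ge4c_0r^2$, so (6.1) gives $W_{\mathfrak c}\le e^{\theta H-\sqrt H}$ there. Summing over cells,
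$$\mathcal LW\le-cH^{1-\kappa}(W-1)+CH^{N+1}e^{\theta H-\sqrt H}.$$
Since $W\ge e^{\theta H}$, the last term is absorbed for large $H$. This proves Theorem 2. ∎

## 7. Proof of Theorem 1(a) and (b)

We return to the original variables and put $P=P_{0,\tau}$.

**Lemma 10.** *The kernel $P$ is irreducible and aperiodic, and every compact set is small.*

*Proof.* The noise is additive. So, near any driving path for which it exists, the solution is a $C^1$ function of the initial point and of the driving path. Suitable driving paths cancel friction and forcing and realise any trajectory of the control system $\dot x=X(x)+u(t)\partial_{p_1}$. Here $X$ is the Hamiltonian vector field of $H$.

We use the following classical theorem [Ju, Chapter 4]. A control-affine system on a connected manifold, with unrestricted controls, is controllable if it satisfies the Lie algebra rank condition and its drift has a dense set of recurrent points. These hypotheses hold by Lemma 6 and Poincaré recurrence.

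So every $x$ can be steered to $x_*=(q_*,0)$, where $q_*$ minimises the potential energy, and then held there. Wiener measure has full support. Hence for every open neighbourhood $\mathcal O$ of $x_*$ there is an $n$ with $P^n(x,\mathcal O)>0$.

The Hessian of the potential at $q_*$ is tridiagonal with nonzero off-diagonal entries. In case (R) this is because $V_i'=0$ there. So the linearised control system at $x_*$ satisfies Kalman's rank condition. Consider the driving path that holds the system at $x_*$ on $[0,\tau]$. There are then $2N$ orthonormal Cameron–Martin directions in which the derivative of the endpoint at this path is invertible.

The coordinates of the Brownian path in these directions are standard Gaussians, independent of the remainder of the path. Condition on that remainder and apply the inverse function theorem with parameters. For a small open neighbourhood $\mathcal O$ of $x_*$ we obtain
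$$P(x,\cdot)\ge c\operatorname{Leb}(\cdot\cap\mathcal O)\qquad(x\in\mathcal O).$$
This gives irreducibility and aperiodicity. Since $x\mapsto P^n(x,\mathcal O)$ is lower semicontinuous, a finite covering shows that compact sets are small. ∎

Let $\bar\kappa=\max(\kappa,1)$ and $\varphi(w)=cw(C+\log w)^{1-\bar\kappa}$. For $C$ large, $\varphi$ is increasing and concave on $[1,\infty)$. For $c$ small, Theorem 2 gives $\mathcal LW\le C'-\varphi(W)$ everywhere. By concavity, for $0\le t\le\tau$,
$$\mathcal L\big(W+t\varphi(W)\big)\le\varphi(W)+(1+t\varphi'(W))\,\mathcal LW\le C''.$$
Put $W_0=W(0,\cdot)$ and $\mathsf V=W_0+\tau\varphi(W_0)$. Dynkin's formula and Fatou's lemma give $P\mathsf V\le W_0+C$. Hence, for a compact set $\mathcal K$,
$$P\mathsf V\le\mathsf V-c\,\varphi(\mathsf V)+C\mathbf 1_{\mathcal K}.\tag{7.1}$$

We now apply the standard drift theorems: [MT, Theorem 11.3.4], together with [DFMS, Proposition 2.5] if $\bar\kappa>1$ and [MT, Theorem 15.0.1] if $\bar\kappa=1$. They state that an irreducible aperiodic kernel satisfying (7.1) with $\mathcal K$ small is positive Harris recurrent, that its unique invariant probability measure $\pi_0$ integrates $\varphi(\mathsf V)$, and that
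$$\|P^n(x,\cdot)-P^n(y,\cdot)\|_{TV}\le C\,\frac{\mathsf V(x)+\mathsf V(y)}{\varrho(n)}.$$
Here $\varrho$ is geometric if $\bar\kappa=1$. Otherwise $\varrho=\varphi\circ\Phi^{-1}$, with $\Phi(w)=\int_1^wdx/(c\varphi(x))$. In both cases $\varrho(n)\ge c\exp(cn^{1/\bar\kappa})$.

This holds for every $\theta<1/\max T_b$. So $\pi_0(e^{\theta H})<\infty$ for every such $\theta$. Put $\pi_t=\pi_0P_{0,t}$. The bound $\mathcal LW\le C'$ extends the moment estimate to all $t$. Uniqueness of the family follows from uniqueness of $\pi_0$. If the $S_b$ are constant, each $\pi_t$ is $P$-invariant and hence equals $\pi_0$. This proves (a).

For (b), construct $\mathsf V$ with some $\theta'<\theta$, so that $\mathsf V\le Ce^{\theta H}$. Integrate the last display in $y$ against $\pi_0$. The total variation distance is nonincreasing in time, which covers the times between multiples of $\tau$. ∎

## 8. Proof of Theorem 1(c)

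Let $\ell=1$, so that $\kappa=2d(1-1/k)\ge1$. Keep $W$ and $\delta$ from Theorem 2. We show that energy placed on a deepest site stays there for a time close to $E^\kappa$.

Take a small $\delta'>0$ with $2M\delta'<\delta$. Let $i_0$ be a site at distance $d$ from $\mathcal B$. Let $v$ be supported on $i_0$, with $h(I^*)=1$, and let $\rho=E^{-\delta'}$. For all large $E$, the triple $(E,\rho,v)$ is a cell for the parameter $\delta'$.

Case II of Section 5 applies, with $j_b\ge d$ and $\mathfrak m_b=1$. So (5.5) gives
$$|\mathcal L\widetilde G|+\sum_b|D_b\widetilde G|^2\le CE^{-\kappa}\rho^{-4d}.\tag{8.1}$$
Start the process at time 0 from a point $x$ of the cell with $\Delta=0$. Put
$$t=r^3\rho^{4d}E^\kappa=E^{\kappa-(3M+4d)\delta'}.$$
Stop the process at time $t$ or on reaching the boundary of $\mathcal D_1$, whichever comes first.

If it reaches the boundary, then $\mathcal H-\widetilde G$ has increased by at least $3c_0r^2$, by (2.5), (2.7) and (5.5). So at the stopping time one of two events has occurred.

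* **$\mathcal H$ has increased by at least $c_0r^2$.** The stopped process $W$ is a supermartingale. By the two-sided bound in Theorem 2, this event has probability at most $\exp(CE^{1-\delta}-\theta c_0Er^2)$. This tends to zero because $2M\delta'<\delta$.
* **$\widetilde G$ has changed by at least $c_0r^2$.** By Itô's formula, (2.2) and (8.1), the expected absolute change is at most $C(r^3+E^{-1/2}r^{3/2})=o(r^2)$. So this probability also tends to zero.

Hence $P_{0,t}(x,\{H\ge E/4\})\to1$ as $E\to\infty$. By part (a), $\pi_t(H\ge E/4)\to0$. Since $H(x)\le4E$, for all large $t$
$$R_\theta(t)\ge\tfrac12\exp\big(-4\theta\,t^{1/(\kappa-(3M+4d)\delta')}\big).$$
As $\delta'$ is arbitrarily small, (c) follows. ∎

## References

[Ca] P. Carmona, Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths, *Stochastic Process. Appl.* 117 (2007), 1076–1092.

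[CE] N. Cuneo, J.-P. Eckmann, Non-equilibrium steady states for chains of four rotors, *Comm. Math. Phys.* 345 (2016), 185–221.

[CEHR] N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet, Non-equilibrium steady states for networks of oscillators, *Electron. J. Probab.* 23 (2018), no. 55.

[CEP] N. Cuneo, J.-P. Eckmann, C. Poquet, Non-equilibrium steady state and subgeometric ergodicity for a chain of three coupled rotors, *Nonlinearity* 28 (2015), 2397–2421.

[CEW] N. Cuneo, J.-P. Eckmann, C. E. Wayne, Energy dissipation in Hamiltonian chains of rotators, arXiv:1702.06464.

[CP] N. Cuneo, C. Poquet, On the relaxation rate of short chains of rotors interacting with Langevin thermostats, *Electron. Commun. Probab.* 22 (2017), no. 35.

[DFMS] R. Douc, G. Fort, E. Moulines, P. Soulier, Practical drift conditions for subgeometric rates of convergence, *Ann. Appl. Probab.* 14 (2004), 1353–1377.

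[DH] W. De Roeck, F. Huveneers, Asymptotic localization of energy in non-disordered oscillator chains, arXiv:1305.5127.

[DLS] A. Dymov, L. Lokutsievskiy, A. Sarychev, Strict Lyapunov functions and energy decay in Hamiltonian chains with degenerate damping, arXiv:2406.19499.

[EH] J.-P. Eckmann, M. Hairer, Non-equilibrium statistical mechanics of strongly anharmonic chains of oscillators, *Comm. Math. Phys.* 212 (2000), 105–164.

[EPR] J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet, Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures, *Comm. Math. Phys.* 201 (1999), 657–697.

[HM] M. Hairer, J. C. Mattingly, Slow energy dissipation in anharmonic oscillator chains, *Comm. Pure Appl. Math.* 62 (2009), 999–1032.

[Ho] S. Holbach, Positive Harris recurrence for degenerate diffusions with internal variables and randomly perturbed time-periodic input, arXiv:1907.13585.

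[Ju] V. Jurdjevic, *Geometric Control Theory*, Cambridge University Press, 1997.

[Lo] P. Lochak, Canonical perturbation theory via simultaneous approximation, *Russian Math. Surveys* 47:6 (1992), 57–133.

[MT] S. Meyn, R. Tweedie, *Markov Chains and Stochastic Stability*, 2nd ed., Cambridge University Press, 2009.

[Ne] N. N. Nekhoroshev, An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems, *Russian Math. Surveys* 32:6 (1977), 1–65.

[RT] L. Rey-Bellet, L. E. Thomas, Exponential convergence to non-equilibrium stationary states in classical statistical mechanics, *Comm. Math. Phys.* 225 (2002), 305–329.
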